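\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor_{N}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Limits of energies for arbitrary targets]{On the limits of the Ginzburg--Landau energy and the $p$-energy for arbitrary target manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the $\Gamma$-limit of the Ginzburg--Landau energy, and of the $p$-energy as $p$ increases to an integer $k\geq2$, for every compact target and in every dimension $n>k$. In particular, the least energies converge to the value of a homotopical Plateau problem, even when the fundamental group of the target is not abelian, and the energy of minimizers concentrates on a stationary varifold with quantized density.
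\end{abstract}
\maketitle

\section{Introduction\label{sec1}}

Let $N\subset\R^{l}$ be a smooth compact connected manifold without boundary, $\Omega\subset\R^{n}$ a bounded open set with smooth boundary, $2\leq k<n$ an integer and $m=n-k$. Let $F:\R^{l}\to[0,\infty)$ be continuous, with $F^{-1}(0)=N$ and $\liminf_{|y|\to\infty}F(y)>0$. Defects of codimension $k$ are usually modelled by letting $\eps\in(0,\frac12]$ tend to $0$ in one of the energies
\begin{align}
E_{\eps}(u)&=\eps\int_{\Omega}|du|^{k-\eps}, && u\in W^{1,k-\eps}(\Omega,N),\label{eq1.1}\\
E_{\eps}(u)&=\frac{1}{|\log\eps|}\int_{\Omega}\left(|du|^{k}+\eps^{-k}F(u)\right), && u\in W^{1,k}(\Omega,\R^{l}).\label{eq1.2}
\end{align}
For $N=S^{k-1}$, the limit of (\ref{eq1.2}) is a multiple of the area of an $m$-dimensional integral current \cite{LR,JS,ABO}. This was extended in \cite{CO} to targets which are $(k-2)$-connected and have abelian fundamental group, the currents being replaced by flat chains with coefficients in $\pi_{k-1}(N)$. The same targets were treated for (\ref{eq1.1}) in \cite{CLOO}. These hypotheses exclude basic examples such as biaxial nematic liquid crystals, where $k=2$ and $\pi_{1}(N)$ is the quaternion group \cite{Me}. Arbitrary targets were studied for $n=k=2$ in \cite{MRV,VV}. For $n=3$, $k=2$ and $\pi_{1}(N)$ finite, it was shown in \cite{BVV} that minimizers of (\ref{eq1.1}) concentrate on a network of segments which locally minimizes a weighted length. As far as we know, the $\Gamma$-limit for $n>k$ has remained unknown once the hypotheses of \cite{CO} are dropped. Our purpose is to determine it for every $N$.

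We need some notation. For $\gamma\in C(S^{k-1},N)$ and $k-\frac12\leq p\leq k$, let
\[
\|\gamma\|_{p}=\inf\sum_{j=1}^{s}\int_{S^{k-1}}|d\gamma_{j}|^{p},\qquad\|\gamma\|=\|\gamma\|_{k}.
\]
The infimum is over all $s\geq0$ and all smooth $\gamma_{j}:S^{k-1}\to N$ such that $\gamma,\gamma_{1},\dots,\gamma_{s}$ are the boundary values of a continuous map to $N$ from a $k$-ball with $s$ disjoint round holes. For $k=2$ this is, up to a factor, the singular energy in \cite{MRV}. We call $\|\gamma\|$ the cost of $\gamma$. The set $\mathcal{V}$ of all costs is closed and discrete (Lemma \ref{lem2.1}), and we put $\fl{t}=\max(\mathcal{V}\cap[0,t])$.

For $V\subset\R^{n}$ open, we write $v\in\mathcal{R}(V)$ if $v:V\setminus\Sigma_{v}\to N$ is locally Lipschitz, where $\Sigma_{v}$ is a specified compact set such that
\begin{itemize}
\item $\Sigma_{v}$ is a Lipschitz image of a bounded subset of $\R^{m}$, and it is a smooth $m$-dimensional submanifold near $\Hh^{m}$-almost each of its points;
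\item $|dv|\leq C/\delta_{v}$, where $\delta_{v}=\min\{1,\dist(\cdot,\Sigma_{v})\}$.
\end{itemize}
At a smooth point $z\in\Sigma_{v}\cap V$, let $\kappa_{v}(z)$ be the cost of $v$ on a small $(k-1)$-sphere linking $\Sigma_{v}$. We set $v_{\eps}=v$ in case (\ref{eq1.1}) and $v_{\eps}=\min\{1,\delta_{v}/\eps\}v$ in case (\ref{eq1.2}).

Fix a boundary datum $g\in\mathcal{R}(V)$, where $V$ is a neighborhood of $\partial\Omega$, $\Sigma_{g}$ is a smoothly embedded finite simplicial complex and $\Hh^{m}(\Sigma_{g}\cap\partial\Omega)=0$. Let $\mathcal{A}_{\eps}$ be the set of maps in the domain of $E_{\eps}$ with trace $g_{\eps}$ on $\partial\Omega$, and let
\begin{gather*}
\mathcal{R}_{g}=\{v\in\mathcal{R}(\Omega\cup V):v=g\text{ and }\Sigma_{v}=\Sigma_{g}\text{ outside a compact subset of }\Omega\},\\
\M(v)=\int_{\Sigma_{v}\cap\Omega}\kappa_{v}\,d\Hh^{m}.
\end{gather*}

We compare the defects of two maps by testing them on generic $(k-1)$-dimensional polyhedra, in the spirit of White \cite{W1}. Let $\pi_{N}:\mathcal{U}\to N$ be the nearest point projection of a tubular neighborhood. For a compact polyhedron $L\subset\R^{n}$, put $\Omega_{L}=\{\xi:\xi+L\subset\Omega\}$. If $\dim L\leq k-1$ and $u\in W^{1,k-1/2}(\Omega,\R^{l})$, then $u(\xi+\cdot)$ is continuous on $L$ for a.e. $\xi\in\Omega_{L}$. Let $[u]_{L,\xi}\in[L,N]$ be the homotopy class of $\pi_{N}\circ u(\xi+\cdot)$, or the symbol $\ast$ if $u(\xi+L)\not\subset\mathcal{U}$. Listing the polyhedra of dimension at most $k-1$ with rational vertices as $L_{1},L_{2},\dots$, we get a pseudometric
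\[
D(u,v)=\sum_{j}2^{-j}\left|\{\xi\in\Omega_{L_{j}}:[u]_{L_{j},\xi}\neq[v]_{L_{j},\xi}\}\right|.
\]

\begin{theorem}\label{thm1.1}
Let $N$ be any smooth compact connected manifold without boundary, and let $E_{\eps}$ be given by (\ref{eq1.1}) or (\ref{eq1.2}).
\begin{enumerate}
\item[(a)] Assume $\eps_{i}\to0$, $u_{i}\in\mathcal{A}_{\eps_{i}}$, and the energy measures of $u_{i}$ converge weakly to a finite measure $\mu$ on $\overline{\Omega}$ with rectifiable part $\theta\Hh^{m}\llcorner R$. Then there are $v_{i}\in\mathcal{R}_{g}$ such that $D(u_{i},v_{i})\to0$ and
\[
\limsup_{i\to\infty}\M(v_{i})\leq\int_{R}\fl{\theta}\,d\Hh^{m}\leq\lim_{i\to\infty}E_{\eps_{i}}(u_{i}).
\]
\item[(b)] Let $v\in\mathcal{R}_{g}$. If $\eps_{i}\to0$, $u_{i}\in\mathcal{A}_{\eps_{i}}$ and $D(u_{i},v)\to0$, then $\liminf E_{\eps_{i}}(u_{i})\geq\M(v)$. There are $u_{\eps}\in\mathcal{A}_{\eps}$ with $D(u_{\eps},v)\to0$ and $E_{\eps}(u_{\eps})\to\M(v)$.
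\item[(c)] If $\pi_{1}(N),\dots,\pi_{k-1}(N)$ are finite, then every sequence as in \textup{(a)} has a subsequence which is Cauchy for $D$.
\end{enumerate}
\end{theorem}

Here the energy measure of $u$ is obtained by restricting the integral in $E_{\eps}(u)$ to Borel sets. The rectifiable part of $\mu$ is the largest measure $\theta\Hh^{m}\llcorner R\leq\mu$ with $R$ countably $m$-rectifiable and $\theta>0$ on $R$. Parts (a) and (b) imply that, in the completion with respect to $D$, the energies $E_{\eps}$ $\Gamma$-converge to the lower semicontinuous envelope of $\M$, and that this envelope agrees with $\M$ on $\mathcal{R}_{g}$. Since (a) does not require $u_{i}$ to converge, no finiteness assumption is needed for the following consequence.

\begin{corollary}\label{cor1.1}
For every $N$ and both energies, with $\inf\emptyset=\infty$,
\[
\lim_{\eps\to0}\,\inf_{\mathcal{A}_{\eps}}E_{\eps}=\inf_{\mathcal{R}_{g}}\M.
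\]
If this number is finite and equals $\lim E_{\eps_{i}}(u_{i})$, where $\eps_{i}\to0$ and $u_{i}\in\mathcal{A}_{\eps_{i}}$, then every weak limit of the energy measures has the form $\theta\Hh^{m}\llcorner R$ with $R$ countably $m$-rectifiable and $\theta\in\mathcal{V}$ a.e. The associated varifold is stationary in $\Omega$.
\end{corollary}

For example, let $k=2$ and let $N$ be the quotient of the unit sphere $S^{3}$ by the quaternion group. Then $\mathcal{V}=\{0,\frac{\pi}{8},\frac{\pi}{4}\}$, so in every dimension the limit is $\frac{\pi}{8}$ times a stationary integral varifold of multiplicity one or two. Our results concern the energy and the topology of the defects. Whether minimizers converge to a harmonic map away from the defects for every $N$ is a different question, which is not answered here.

Since the defects cannot be added as chains, we follow the scheme which Hang \cite{H} used for weak limits of smooth maps. A result on a single cell is applied to all cells of a generically translated complex, a new map is built by induction on the skeleta, and a prescribed map is inserted in a cell by folding the old one through an inversion. We borrow these constructions, but no theorem of \cite{H} is used. By itself the scheme loses a dimensional constant. The sharp constant comes from Lemma \ref{lem2.4}, which tells us how to orient the cells.

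Section \ref{sec2} contains the estimate on one cell and the lemmas derived from it, together with the folding construction. Theorem \ref{thm1.1} and Corollary \ref{cor1.1} are proved in Section \ref{sec3}.

\section{Some preparatory lemmas\label{sec2}}

The number $\|\gamma\|_{p}$ is unchanged by homotopies and by homeomorphisms of the sphere, so it makes sense for maps on the boundary of any convex $k$-polytope. For $\R^{l}$-valued $\gamma$ we set $\|\gamma\|=\|\pi_{N}\circ\gamma\|$ if the image lies in $\mathcal{U}$, and $\|\gamma\|=\infty$ otherwise. By definition $\|\cdot\|_{p}$ is subadditive: for a continuous map on a ball with holes, its value on the outer boundary is at most the sum of its values on the inner ones. In particular, for a map on the $(k-1)$-skeleton of a convex $(k+1)$-polytope, the cost around one facet is at most the sum of the costs around the others.

\begin{lemma}\label{lem2.1}
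There is a $c_{0}=c_{0}(k,N)>0$ such that $\|\gamma\|_{p}\geq c_{0}$ unless $\gamma$ is null-homotopic. For each $T>0$, the set $\mathcal{V}\cap[0,T]$ is finite, and $\min\{\|\gamma\|,T\}\leq\|\gamma\|_{p}+o(1)$ as $p\to k$, uniformly in $\gamma$.
\end{lemma}

\begin{proof}
Let $\lambda_{p}$ denote the infimum of the $p$-energy in a free homotopy class. We have $p\geq k-\frac12>\dim S^{k-1}$. By Morrey's inequality and the Arzel\`a--Ascoli theorem, $\lambda_{p}\geq c_{0}$ on nontrivial classes, and only finitely many classes satisfy $\lambda_{p}\leq T+1$ for some $p$. The same compactness and lower semicontinuity give $\liminf_{p\to k}\lambda_{p}\geq\lambda_{k}$ on each class. If $\|\gamma\|_{p}\leq T$, then $\|\gamma\|_{p}$ is therefore a sum of at most $T/c_{0}$ values of $\lambda_{p}$ on this finite list, and the assertions follow.
\end{proof}

Thus $\fl{t}=0$ for $t<c_{0}$, and $\fl{t+s}=\fl{t}$ for all $s\geq0$ that are small enough, depending on $t$. The next lemma is a form of the ball construction of Jerrard \cite{J1} and Sandier \cite{S}.

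\begin{lemma}\label{lem2.2}
Let $\sigma\subset\R^{k}$ be a convex $k$-polytope and $A\subset\sigma$ a finite union of closed balls or points, with sum of radii at most $r_{0}$. Assume $r>r_{0}$ and $\dist(A,\partial\sigma)>2r$. Let $w:\sigma\setminus A\to N$ be continuous and of class $W^{1,p}$, $k-\frac12\leq p\leq k$. Then, with $e=\|w|_{\partial\sigma}\|_{p}$ and $\alpha=p+1-k$,
\[
\int_{\sigma\setminus A}|dw|^{p}\geq c_{0}^{1-\alpha}e^{\alpha}\int_{r_{0}}^{r}\varrho^{-\alpha}\,d\varrho.
\]
\end{lemma}

\begin{proof}
We may assume $e>0$. Whenever two balls meet, replace them by a ball which contains both and whose radius is the sum of theirs. While the balls are disjoint, let the radius $r_{j}$ of the $j$-th one grow with speed $e_{j}$, the value of $\|\cdot\|_{p}$ for $w$ on a slightly larger sphere. Stop when $\varrho=\sum r_{j}$ reaches $r$. Every ball meets $A$, so it stays inside $\sigma$, and $\varrho'=\sum e_{j}\geq e$. At a.e. time the $j$-th sphere carries energy at least $e_{j}r_{j}^{-\alpha}$. By H\"older's inequality, the energy swept out per unit time is at least
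\[
\sum_{e_{j}>0}e_{j}^{2}r_{j}^{-\alpha}\geq c_{0}^{1-\alpha}\sum_{e_{j}>0}e_{j}^{1+\alpha}r_{j}^{-\alpha}\geq c_{0}^{1-\alpha}\Big(\sum e_{j}\Big)^{1+\alpha}\varrho^{-\alpha}\geq c_{0}^{1-\alpha}e^{\alpha}\varrho^{-\alpha}\varrho'.
\]
Integrate in time.
\end{proof}

Here is the estimate on one cell. For $k=2$, sharper versions can be found in \cite{MRV,VV}. We write $E_{\eps}(w,S)$ for the energy of $w|_{S}$, computed with tangential derivatives and the Hausdorff measure of $S$.

\begin{proposition}\label{prop2.1}
Let $\sigma$ be a convex $k$-polytope and $\eps_{i}\to0$. If $E_{\eps_{i}}(w_{i},\sigma)$ and $E_{\eps_{i}}(w_{i},\partial\sigma)$ are bounded, then $\|w_{i}|_{\partial\sigma}\|\leq E_{\eps_{i}}(w_{i},\sigma)+o(1)$.
\end{proposition}

\begin{proof}
We drop the index $i$, assume $0$ is interior to $\sigma$, and put $\sigma_{t}=(1+t)\sigma$, $\gamma=w|_{\partial\sigma}$. Fix a small $t>0$ and extend $w$ to $\sigma_{2t}$ so that it is constant on rays outside $\sigma$. This adds at most $Ct$ to the energy, so it suffices to prove $\|\gamma\|\leq E_{\eps}(w,\sigma_{2t})+o(1)$. We use Lemma \ref{lem2.2} on $\sigma_{2t}$ with $r=c(\sigma)t$.

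In case (\ref{eq1.1}) let $p=k-\eps$. Since $k-1<p<k$, the maps which are continuous off a finite set are strongly dense in $W^{1,p}(\sigma_{2t},N)$ (see \cite{B,HL}). Take such maps converging to $w$. Along a subsequence they converge in $W^{1,p}(\partial\sigma_{s})$, hence uniformly there, for a.e. $s\in(0,t)$. Redefine them to be constant on rays outside one such $\sigma_{s}$. They still converge to $w$, and Lemma \ref{lem2.2} with $r_{0}=0$ gives
\[
E_{\eps}(w,\sigma_{2t})\geq(c_{0}r)^{\eps}\|\gamma\|_{p}^{1-\eps}.
\]
Hence $\|\gamma\|_{p}$ is bounded and we conclude by Lemma \ref{lem2.1}.

In case (\ref{eq1.2}) we may replace $F$ by $\min\{F,1\}$. Let $\tau$ have dimension $j\leq k-1$, and be either a fixed convex polytope or a cube of side at least $\eps$. Then
\begin{equation}\label{eq2.1}
\int_{\tau}\left(|dw|^{k}+\eps^{-k}F(w)\right)=o(\eps^{-1})\quad\text{implies}\quad\sup_{\tau}\dist(w,N)\to0.
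\end{equation}
Indeed, by Morrey's inequality the oscillation of $w$ on $\eps$-balls of $\tau$ tends to $0$. A point where $w$ stays away from $N$ would then contribute at least $c\eps^{j-k}\geq c\eps^{-1}$ to the integral.

So $\dist(w,N)\to0$ uniformly outside $\sigma$. Mollifying inside $\sigma_{t}$, we may assume $w$ is continuous. Cover $\sigma_{t}$ by the cubes $q$ of a grid of side $s=\eps|\log\eps|^{2}$, placed by Fubini's theorem so that
\[
\sum_{q}\int_{\partial q}\left(|dw|^{k}+\eps^{-k}F(w)\right)\leq C|\log\eps|/s=o(\eps^{-1}).
\]
By (\ref{eq2.1}), $\dist(w,N)\to0$ uniformly on all the $\partial q$. Fix a small $\eta>0$ and call $q$ bad if the oscillation of $w$ on $\partial q$ exceeds $\eta$. Then $s\int_{\partial q}|dw|^{k}\geq c\eta^{k}$, so the bad cubes are covered by a union $A$ of balls with sum of radii at most $r_{0}=C(\eta)\eps|\log\eps|^{3}$. On every other cube, compose $w$ with the nearest point projection onto a closed ball of radius $\eta$ containing $w(\partial q)$. Composing next with $\pi_{N}$, we get a continuous map $\sigma_{2t}\setminus A\to N$ whose differential is bounded by $(1+C\eta)|dw|$. Lemma \ref{lem2.2} with $p=k$ gives
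\[
(1+C\eta)\int_{\sigma_{2t}}|dw|^{k}\geq\|\gamma\|\log(r/r_{0})=(1-o(1))\|\gamma\|\,|\log\eps|.
\]
As $\eta$ is arbitrary, the proof is complete.
\end{proof}

In the next two lemmas $U\subset\R^{n}$ is bounded and open, $\eps_{i}\to0$, and $u_{i}$ are maps on $U$ whose energy measures converge weakly on $\overline{U}$ to a measure $\mu$ of finite mass $|\mu|$. Recall that, for almost every translate of a finite complex, the restrictions of a Sobolev map to the cells are Sobolev maps with matching traces (see \cite{W1} and section 3 of \cite{HL}). By Fubini's theorem, their energies are bounded in the mean. For a convex $k$-polytope $\sigma\subset\R^{n}$ and a.e. $x\in U_{\sigma}$, let
\[
e_{i}^{\sigma}(x)=\|u_{i}|_{x+\partial\sigma}\|\in\mathcal{V}\cup\{\infty\}.
\]

\begin{lemma}\label{lem2.3}
For $T>0$ and $0\leq\varphi\in C_{c}(U_{\sigma})$,
\begin{equation}\label{eq2.2}
\limsup_{i\to\infty}\int\varphi\min\{e_{i}^{\sigma},T\}\,dx\leq\int\!\!\int_{\sigma}\varphi(z-y)\,d\Hh^{k}(y)\,d\mu(z).
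\end{equation}
Let $W$ be a triangulated compact polyhedron of dimension at most $k$. Let $B_{i}$ be the set of $x\in U_{W}$ for which $\pi_{N}\circ u_{i}$ is not defined on the whole $(k-1)$-skeleton of $x+W$, or has no continuous extension from that skeleton to $x+W$. Then
\begin{equation}\label{eq2.3}
\limsup_{i\to\infty}|B_{i}|\leq c_{0}^{-1}|\mu|\,\Hh^{k}(W).
\end{equation}
\end{lemma}

\begin{proof}
Outside a set of $x$ of measure at most $C/T'$, we have $E_{\eps_{i}}(u_{i},x+\partial\sigma)\leq T'$. For these $x$, Proposition \ref{prop2.1} gives $\min\{e_{i}^{\sigma}(x),T\}\leq E_{\eps_{i}}(u_{i},x+\sigma)+o(1)$ uniformly. Multiply by $\varphi$, integrate, and let $i\to\infty$ and then $T'\to\infty$. This proves (\ref{eq2.2}).

In the same way, (\ref{eq2.1}) shows that $u_{i}$ maps the $(k-1)$-skeleton of $x+W$ into $\mathcal{U}$ outside a set of $x$ of measure $o(1)$. If it does so and there is no extension, then $e_{i}^{\sigma}(x)\geq c_{0}$ for some $k$-simplex $\sigma$ of $W$. Hence (\ref{eq2.3}) follows from (\ref{eq2.2}).
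\end{proof}

Suppose $\sigma$ lies in a linear $k$-plane $P$. Disintegrating $\mu$, we write
\[
\mu=\int_{P^{\perp}}\mu_{y}\,dy+\mu',
\]
where $\mu_{y}$ is a measure on $y+P$, and $\mu'$ is concentrated on a set whose projection to $P^{\perp}$ is Lebesgue null. If $e_{i}^{\sigma}\to e^{\sigma}$ a.e., then taking absolutely continuous parts in (\ref{eq2.2}) and using that $\mathcal{V}$ is closed, we get
\begin{equation}\label{eq2.4}
e^{\sigma}(x)\leq\fl{\mu_{y}(x+\sigma)}\quad\text{for a.e. }y\in P^{\perp}\text{ and a.e. }x\in y+P.
\end{equation}

The following lemma says that small cubes see only the rectifiable part of $\mu$, and see little of it when they are nearly tangent to it. It replaces the rectifiability theorem for flat chains \cite{W2}. The idea that slices have bounded variation is known from that theory (see \cite{J2}); we apply it to the real valued function $e^{\sigma}$.

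\begin{lemma}\label{lem2.4}
Let $\theta\Hh^{m}\llcorner R$ be the rectifiable part of $\mu$. There are a subsequence and a countable dense set $\mathcal{O}$ of orthonormal frames with the following property. Let $\sigma$ be a unit $k$-cube centered at $0$ with edges taken from a frame in $\mathcal{O}$, let $P$ be its plane, and let $J(z)$ be the Jacobian of the orthogonal projection $T_{z}R\to P^{\perp}$. Then $e_{i}^{h\sigma}\to e^{h\sigma}$ a.e. for each $h=2^{-j}$, the measures $\nu_{h}=h^{-k}e^{h\sigma}dx$ have mass at most $|\mu|$, and each of their weak limits $\nu$ in $U$, as $h\to0$, satisfies
\[
\nu\leq\Phi_{\sigma}\Hh^{m}\llcorner R,\qquad\Phi_{\sigma}=\min\left\{J\fl{\theta/J},\;C(n)J^{1/n}\theta\right\}.
\]
Here $\Phi_{\sigma}=0$ where $J=0$.
\end{lemma}

\begin{proof}
Let $R_{0}$ be the set where the $m$-density of $\mu$ is zero. Its complement is $\sigma$-finite for $\Hh^{m}$. By the standard density theorems we may choose $R$ so that $\mu\llcorner R=\theta\Hh^{m}\llcorner R$ and $\mu$ is concentrated on a disjoint union $R\cup R_{0}\cup Z$, where $Z$ is purely unrectifiable and $\sigma$-finite for $\Hh^{m}$. By the Besicovitch--Federer theorem (section 3.3 of \cite{F}), the projection of $Z$ to $P^{\perp}$ is null for a.e. $P$. Choose $\mathcal{O}$ so that this holds for all coordinate $k$-planes of its frames.

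For a small vector $b\notin P$, subadditivity on the prism $x+h\sigma+[0,b]$ gives
\[
\left|\min\{e_{i}^{h\sigma}(x+b),T\}-\min\{e_{i}^{h\sigma}(x),T\}\right|\leq\sum_{\tau}\min\{e_{i}^{\tau+[0,b]}(x),T\},
\]
where $\tau$ runs over the facets of $h\sigma$. Each $\tau+[0,b]$ has volume at most $h^{k-1}|b|$. By (\ref{eq2.2}) and Fatou's lemma, the $L_{loc}^{1}$ distance from $\min\{e_{i}^{h\sigma},T\}$ to its mollification at scale $s$ has upper limit $O(s)$ as $i\to\infty$. So this sequence is precompact in $L_{loc}^{1}$, and a diagonal argument gives the limits $e=e^{h\sigma}$. The bound on the mass of $\nu_{h}$ follows from (\ref{eq2.2}).

Let $q$ be an open $n$-cube of side $h$ whose closed $nh$-neighborhood $q^{\ast}$ lies in $U$. The last display and (\ref{eq2.2}) show that $e$ has total variation at most $Ch^{k-1}\mu(q^{\ast})$ in $q$, and that $\int_{q}e\leq h^{k}\mu(q^{\ast})$. Let $f_{q}\in[0,1]$ be the fraction of $q$ on which $e\neq0$. By the Sobolev and H\"older inequalities, for every $\eta>0$,
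\begin{equation}\label{eq2.5}
\nu_{h}(q)\leq Cf_{q}^{1/n}\mu(q^{\ast})\leq C\left(\eta+\eta^{1-n}f_{q}\right)\mu(q^{\ast}),\qquad C=C(n).
\end{equation}

Let $\beta_{h}=h^{-k}1_{\{e\neq0\}}dx\leq\nu_{h}/c_{0}$. We may assume $\beta_{h}\rightharpoonup\beta$ along the sequence which defines $\nu$. For a fixed $y$ and small $h$, the inequality $\mu_{y}(x+h\sigma)\geq c_{0}$ holds only if $x+h\sigma$ contains one of the finitely many atoms $z$ of $\mu_{y}$ with mass at least $c_{0}$. In that case $\fl{\mu_{y}(x+h\sigma)}=\fl{\mu_{y}\{z\}}$. Hence (\ref{eq2.4}) and dominated convergence give
\[
\nu\leq\int_{P^{\perp}}\sum_{z}\fl{\mu_{y}\{z\}}\,\delta_{z}\,dy,\qquad\beta\leq\int_{P^{\perp}}\sum_{\mu_{y}\{z\}\geq c_{0}}\delta_{z}\,dy.
\]
In particular $\nu\leq\mu$ and $\nu(Z)=0$. By the area formula, $\mu_{y}\llcorner R$ consists of atoms of mass $\theta/J$ at the points of $R\cap(y+P)$. Therefore
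\begin{equation}\label{eq2.6}
\nu\llcorner R\leq J\fl{\theta/J}\,\Hh^{m}\llcorner R,\qquad\beta\llcorner R\leq J\,\Hh^{m}\llcorner R.
\end{equation}

Now let $S\subset U$ be compact, with $\mu(B_{r}(z))\leq Tr^{m}$ for all $z\in S$ and all $r$ below some threshold. Since $\beta_{h}(q)=f_{q}h^{m}$, for small $h$ we have
\[
f_{q}\,\mu(q^{\ast})\leq CT\beta_{h}(q)+\mu(q^{\ast}\setminus S).
\]
Insert this in (\ref{eq2.5}) and sum over the cubes of a grid which meet a small neighborhood of $S$. Letting $h\to0$ and then shrinking the neighborhood, we get
\begin{equation}\label{eq2.7}
\nu(S)\leq C\eta\,\mu(S)+C\eta^{1-n}T\beta(S).
\end{equation}
By Egorov's theorem, $\mu$-almost all of $R_{0}\cap U$ is covered by countably many sets $S$ for which every $T>0$ is allowed. Letting $T\to0$ and then $\eta\to0$ gives $\nu(R_{0})=0$. Likewise, up to a $\mu$-null set, every Borel subset of $R\cap U\cap\{J>0\}$ is a countable disjoint union of sets $S$ for which $T\leq C(n)\inf_{S}\theta$ and $J_{0}=\sup_{S}J\leq2\inf_{S}J$. For such a set, (\ref{eq2.6}) gives $T\beta(S)\leq CJ_{0}\mu(S)$. Taking $\eta=J_{0}^{1/n}$ in (\ref{eq2.7}), we find $\nu\leq CJ^{1/n}\mu$ on $R$. Together with (\ref{eq2.6}), this proves the lemma.
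\end{proof}

We turn to upper bounds. A closed subset $S$ of a Lipschitz image of a bounded set in $\R^{m}$ has Minkowski content $\Hh^{m}(S)$ (theorem 3.2.39 of \cite{F}). Integrating over the level sets of $\delta_{v}$, we see that for $v\in\mathcal{R}(V)$ the energy measures of $v_{\eps}$ are locally bounded as $\eps\to0$, and that each weak limit $\mu_{v}$ satisfies
\begin{equation}\label{eq2.8}
\mu_{v}\leq C(k)\Lambda^{k}\,\Hh^{m}\llcorner\Sigma_{v}\quad\text{on any open set where }|dv|\leq\Lambda/\delta_{v}.
\end{equation}
Also $D(v_{\eps},v)\to0$ for $v\in\mathcal{R}_{g}$, because almost every translate of a $(k-1)$-dimensional polyhedron misses $\Sigma_{v}$. To obtain the exact constant we split each defect into its cheapest parts, by means of the inversion in lemma 2.2 of \cite{H}.

\begin{lemma}\label{lem2.5}
For $v\in\mathcal{R}_{g}$ and $\eta>0$, there is a $\tilde{v}\in\mathcal{R}_{g}$ such that $D(v,\tilde{v})\leq\eta$ and $\limsup_{\eps\to0}E_{\eps}(\tilde{v}_{\eps})\leq\M(v)+\eta$.
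\end{lemma}

\begin{proof}
It suffices to get errors $C(v)\eta$. Cover $\Sigma_{v}\cap\Omega$, up to measure $\eta$, by finitely many disjoint closed discs in its smooth part, each having a neighborhood with smooth $(1+\eta)$-bi-Lipschitz coordinates $(x,y)\in\R^{k}\times\R^{m}$ in which $\Sigma_{v}=\{x=0\}$ and the disc is $\{x=0,|y|\leq r\}$. For small $\rho$ the cylinders $Y=\{|x|\leq\rho,|y|\leq r\}$ are disjoint and lie in $\Omega$.

On each disc $\kappa_{v}$ is a constant $\kappa$. Choose $\gamma_{1},\dots,\gamma_{s}$ as in the definition of this cost, with $\sum\int|d\gamma_{j}|^{k}\leq\kappa+\eta$. Adding a constant map, we may assume $s\geq1$. There are a set $A=\{a_{1},\dots,a_{s}\}\subset\{|x|<\rho\}$ with $a_{1}=0$ and a locally Lipschitz map $w:Y\setminus\{x\in A\}\to N$, such that $w=v$ for $|x|=\rho$ and $w=\gamma_{j}(\frac{x-a_{j}}{|x-a_{j}|})$ near $x=a_{j}$. With $t=\min\{1,(r-|y|)/\rho\}$, define on $Y$
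\[
\tilde{v}(x,y)=\begin{cases}
v(x,y), & t\rho\leq|x|\leq\rho;\\
v\left(t^{2}\rho^{2}x/|x|^{2},y\right), & t^{2}\rho\leq|x|\leq t\rho;\\
w\left(x/t^{2},y\right), & |x|\leq t^{2}\rho,
\end{cases}
\]
and let $\tilde{v}=v$ outside the cylinders. The singular set in $Y$ is $\{x\in t^{2}A\}$. As $|dt|\leq1/\rho$, we have $|d\tilde{v}|\leq C/|x|$ in the first two regions and $|d\tilde{v}|\leq C(w)/\dist(x,t^{2}A)$ in the third. So $\tilde{v}\in\mathcal{R}_{g}$. The cylinders shrink into $\Sigma_{v}$ as $\rho\to0$, hence $D(v,\tilde{v})\to0$.

We estimate $\mu_{\tilde{v}}(\overline{\Omega})$. By (\ref{eq2.8}), the sets $\partial\Omega$, $\{|y|=r\}$ and $\{|y|=r-\rho\}$ carry no mass, and the complement of the cylinders carries at most $C(v)\eta$. Where $r-\rho<|y|<r$, the singular set has measure $O(\rho)$. Near it $\tilde{v}=\gamma_{j}(\frac{x-t^{2}a_{j}}{|x-t^{2}a_{j}|})$ and $|d(t^{2}a_{j})|\leq2$, so (\ref{eq2.8}) applies with $\Lambda$ independent of $\rho$, and the mass is $O(\rho)$. Where $|y|<r-\rho$, we have $\tilde{v}=w$, and polar coordinates around the $a_{j}$ show that the mass is at most $(1+C\eta)(\kappa+\eta)$ times the measure of the disc. Summing over the discs and taking $\rho$ small gives the result.
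\end{proof}

\section{Identifying the limit of the energies\label{sec3}}

We now put the cells together.

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Write $\Theta(\mu)=\int_{R}\fl{\theta}\,d\Hh^{m}$. This quantity is monotone in $\mu$, additive on mutually singular measures, and at most $|\mu|$. To prove (a), it is enough to show that for each $\eta\in(0,1)$, every subsequence has a further subsequence along which there are $v_{i}\in\mathcal{R}_{g}$ with
\begin{equation}\label{eq3.1}
D(u_{i},v_{i})\leq C\eta,\qquad\M(v_{i})\leq\Theta(\mu)+C\eta,
\end{equation}
where $C$ does not depend on $\eta$. This is done in Steps 1 to 5. We denote the open $r$-neighborhood of a set $S$ by $S^{r}$.

\medskip\noindent\textbf{Step 1: }We make $u_{i}=g_{\eps_{i}}$ near $\partial\Omega$. Let $s=\dist(\cdot,\partial\Omega)$ on $\overline{\Omega}$. For small $t$, let $\phi$ move each point along the normal to $\partial\Omega$ from depth $s$ to depth
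\[
\psi(s)=\begin{cases}
s, & s\leq t\text{ or }s\geq\sqrt{t};\\
2t-s, & t\leq s\leq2t;\\
(s-2t)/(1-2\sqrt{t}), & 2t\leq s\leq\sqrt{t}.
\end{cases}
\]
Put $\tilde{u}_{i}=g_{\eps_{i}}\circ\phi$ on $\{s\leq2t\}$ and $\tilde{u}_{i}=u_{i}\circ\phi$ on $\{s>2t\}$. Then $\tilde{u}_{i}\in\mathcal{A}_{\eps_{i}}$, and $D(u_{i},\tilde{u}_{i})\to0$ as $t\to0$, uniformly in $i$. Along a subsequence, the energy measures of the two parts converge. By (\ref{eq2.8}) and $\Hh^{m}(\Sigma_{g}\cap\partial\Omega)=0$, the first limit is concentrated on $\{s<2t\}$, and its mass tends to $0$ with $t$. The second is concentrated on $\{s\geq2t\}$, and it is at most $1+C\sqrt{t}$ times the image of $\mu$ under a homeomorphism which is locally $(1+C\sqrt{t})$-bi-Lipschitz. Their sum $\tilde{\mu}$ thus satisfies
\[
\Theta(\tilde{\mu})\leq(1+C\sqrt{t})\int_{R}\fl{(1+C\sqrt{t})\theta}\,d\Hh^{m}+o(1)=\Theta(\mu)+o(1)\quad\text{as }t\to0.
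\]
So we may fix a small $t$ and replace $u_{i}$ by $\tilde{u}_{i}$. Extend $u_{i}$ by $g_{\eps_{i}}$ to $U=\Omega^{t}$, and pass to a subsequence for which the energy measures converge on $\overline{U}$ and Lemma \ref{lem2.4} applies. We keep the letters $\mu,\theta,R$ for this limit, which gives no mass to $\partial\Omega$, and put $\Theta=\Theta(\mu\llcorner\Omega)$.

\medskip\noindent\textbf{Step 2: }We choose the complex. For $O\in\mathcal{O}$, let $\Phi_{O}$ be the sum of $\Phi_{\sigma}$ over the $\binom{n}{k}$ coordinate cubes of $O$. Then $\Phi_{O}\leq\binom{n}{k}\theta$. If $O$ tends to a frame which contains a basis of $T_{z}R$, one of the Jacobians $J(z)$ tends to $1$ and the others tend to $0$. Hence
\[
\inf_{O\in\mathcal{O}}\Phi_{O}(z)\leq\fl{\theta(z)}\quad\text{for a.e. }z\in R.
\]
It follows that there are finitely many disjoint compact sets $S_{j}\subset R$, and frames $O_{j}\in\mathcal{O}$, such that $\Phi_{O_{j}}\leq\fl{\theta}+\eta\theta$ on $S_{j}$ and $\mu(R\setminus\bigcup S_{j})\leq\eta$. Tile $\R^{n}$ by a grid of cubes $Q$ with $\mu(\partial Q)=0$, so small that each meets at most one $S_{j}$. Let $O_{Q}=O_{j}$ if $Q$ meets $S_{j}$, and choose $O_{Q}\in\mathcal{O}$ arbitrarily otherwise. Then
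\begin{equation}\label{eq3.2}
\sum_{Q}\int_{R\cap Q\cap\Omega}\Phi_{O_{Q}}\,d\Hh^{m}\leq\Theta+C\eta.
\end{equation}

Let $\rho<t/5$ be small, and let $h=2^{-j}$ be much smaller than $\rho$ and the side of $Q$. Cut each $Q$ into convex tiles by the cubical grid of side $h$ with frame $O_{Q}$. For $x\in\R^{n}$, call the intersection of all tiles and faces of tiles containing $x$ a cell. The cells are convex polytopes, their relative interiors partition $\R^{n}$, and the boundary of a cell is a union of cells. They have diameter at most $\sqrt{n}h$, and a ball of radius $h$ meets at most $C(n)$ of them. No other control of their shape will be needed.

Let $K$ be the complex generated by the $n$-cells meeting $\Omega^{2\rho}$, and $K_{0}$ the subcomplex generated by those meeting $(\partial\Omega)^{2\rho}$. Let $y_{\Delta}$ be the center of mass of a cell $\Delta$. For a $k$-cell $\sigma$, let $\sigma^{\ast}$ be the union of the $m$-simplices spanned by the centers of the chains $\sigma=\Delta_{k}\subset\Delta_{k+1}\subset\dots\subset\Delta_{n}$ with $\dim\Delta_{j}=j$. Then $\Hh^{m}(\sigma^{\ast})\leq Ch^{m}$. Call $\sigma$ regular if its distance from $\bigcup\partial Q$ exceeds $nh$. In that case $\Hh^{m}(\sigma^{\ast})=h^{m}$. Only $O(h^{1-n})$ of the $k$-cells of $K$ are not regular.

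We translate $K$ by a random vector $a$, whose law has a smooth density $\varphi\leq C(n)\rho^{-n}$ supported in $B_{\rho}(0)$.

\medskip\noindent\textbf{Step 3: }We construct a map $v=v_{i,a}$. For a.e. $a$, all faces of the cells of $a+K_{0}$ are transversal to the simplices of $\Sigma_{g}$. In particular $a+|K_{0}^{k-1}|$ misses $\Sigma_{g}$. By this and (\ref{eq2.3}), with probability tending to $1$ as $i\to\infty$, $u_{i}$ maps $a+|K^{k-1}|$ continuously into $\mathcal{U}$ and equals $g$ on $a+|K_{0}^{k-1}|$. We consider only such $a$.

Set $v=g$ on $a+|K_{0}|$ and outside $\Omega$. On $a+|K^{k-1}|$, let $v$ be a Lipschitz map to $N$ which is homotopic to $\pi_{N}\circ u_{i}$ relative to $a+|K_{0}^{k-1}|$. Then, for $j=k,\dots,n$ in turn and each $j$-cell $\Delta\notin K_{0}$, extend $v$ from $a+\partial\Delta$ to $a+\Delta$ so that it is constant on the rays from $a+y_{\Delta}$. The singular set in $a+\Delta$ is declared to be the center together with the cone over the singular set in $a+\partial\Delta$.

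On each cell, $|dv|$ is bounded by a constant times one plus the reciprocal distance to the singular set in that cell. This holds on the cells of $a+K_{0}$ by transversality, and it is preserved by each extension. The final singular set is a finite union of pieces of $\Sigma_{g}$ and of iterated cones, which overlap only in sets of dimension less than $m$. Thus $v\in\mathcal{R}_{g}$. Taking a cone does not change the homotopy class on a linking sphere. So $\kappa_{v}=e_{i}^{\sigma}(a)$ on $a+\sigma^{\ast}$ for each $k$-cell $\sigma\in K\setminus K_{0}$, while $\kappa_{v}\leq C(g)$ on the cones over $\Sigma_{g}$. Therefore $\M(v)\leq X_{i}(a)$, where
\[
X_{i}(a)=\sum_{\substack{\sigma\in K\setminus K_{0}\\ \dim\sigma=k}}\Hh^{m}(\sigma^{\ast})\,e_{i}^{\sigma}(a)+C\sum_{j=k}^{n}\sum_{\substack{\Delta\in K_{0}\\ \dim\Delta=j}}h^{n-j}\Hh^{j-k}\big(\Sigma_{g}\cap(a+\Delta)\big).
\]

\medskip\noindent\textbf{Step 4: }We claim that if $\rho$ is small, and then $h$ is small, we have
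\begin{equation}\label{eq3.3}
\limsup_{i\to\infty}\int\varphi\min\{X_{i},T\}\,da\leq\Theta+C\eta\quad\text{for all }T>0.
\end{equation}
By the coarea formula for $(z,y)\mapsto z-y$ on $\Sigma_{g}\times\Delta$, the mean of the second sum in $X_{i}$ is at most
\[
C\sum_{j,\Delta}h^{n-j}\int_{\Sigma_{g}}\int_{\Delta}\varphi(z-y)\,d\Hh^{j}(y)\,d\Hh^{m}(z)\leq C\Hh^{m}\big(\Sigma_{g}\cap(\partial\Omega)^{4\rho}\big),
\]
which tends to $0$ with $\rho$. In the first sum, the truncation allows us to use (\ref{eq2.2}) or dominated convergence on each term. By (\ref{eq2.2}), the cells which are not regular contribute at most $O(h^{1-n})h^{m}h^{k}\rho^{-n}|\mu|$, which tends to $0$ with $h$.

Fix $Q$ and a coordinate cube $\sigma_{0}$ of $O_{Q}$. The regular cells of $K\setminus K_{0}$ in $Q$ which are parallel to $\sigma_{0}$ have the form $x_{\sigma}+h\sigma_{0}$. Their centers $x_{\sigma}$ lie in $Q\cap\Omega$, on a translate of a cubic lattice of side $h$. Their contribution is at most
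\[
\sum_{\sigma}h^{m}\int\varphi(a)\,e^{h\sigma_{0}}(x_{\sigma}+a)\,da=\int\Big(h^{n}\sum_{\sigma}\varphi(x-x_{\sigma})\Big)\,d\nu_{h}(x).
\]
The Riemann sum in parentheses vanishes outside $\Omega^{\rho}$, and it is at most $\varphi\ast1_{Q\cap\Omega}+o(1)$ uniformly as $h\to0$. By Lemma \ref{lem2.4}, the upper limit of the integral is at most $\int_{R}(\varphi\ast1_{Q\cap\Omega})\Phi_{\sigma_{0}}\,d\Hh^{m}$. As $\rho\to0$ this tends to $\int_{R\cap Q\cap\Omega}\Phi_{\sigma_{0}}\,d\Hh^{m}$. Summing over $\sigma_{0}$ and $Q$ and using (\ref{eq3.2}), we obtain (\ref{eq3.3}).

Fix such a $\rho$, and let $T$ exceed the right side of (\ref{eq3.3}) by $\eta$. By Markov's inequality, for each small $h$ and all large $i$,
\begin{equation}\label{eq3.4}
\M(v_{i,a})\leq T\quad\text{with probability at least }\eta/(2T).
\end{equation}

\medskip\noindent\textbf{Step 5: }We compare $v_{i,a}$ with $u_{i}$. Let $L$ be a polyhedron of dimension at most $k-1$. The radial projections from the centers $y_{\Delta}$, performed in the cells outside $K_{0}$ of dimension $n,n-1,\dots,k$, give a deformation retraction $r$ onto $|K^{k-1}|\cup|K_{0}|$. It is defined outside a polyhedron of dimension at most $m$, hence on $\zeta+L$ for a.e. $\zeta$ with $\zeta+L\subset|K|$. By construction $v_{i,a}(a+\cdot)=v_{i,a}(a+r(\cdot))$.

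Let $W_{\zeta}$ be the set swept out by $\zeta+L$ under the deformation. In the pyramid with vertex $y_{\Delta}$ over a cell of $\partial\Delta$, a convex polytope which misses the vertex is projected onto a convex polytope, and it sweeps out a convex polytope of at most one more dimension. Since $\zeta+L$ meets $O(h^{1-k})$ cells, $W_{\zeta}$ is a union of $O(h^{1-k})$ convex polytopes of dimension at most $k$ and diameter at most $\sqrt{n}h$. Hence
\[
\Hh^{k}(W_{\zeta})\leq C(L)h.
\]
Triangulate $W_{\zeta}$ so that $\zeta+L$ and $r(\zeta+L)$ lie in its $(k-1)$-skeleton. Suppose that $\pi_{N}\circ u_{i}$ extends continuously from the $(k-1)$-skeleton of $a+W_{\zeta}$, and that $u_{i}=g$ on $a+(r(\zeta+L)\cap|K_{0}|)$, this set being disjoint from $\Sigma_{g}$. Then, as maps on $\zeta+L$,
\[
\pi_{N}\circ u_{i}(a+\cdot)\sim\pi_{N}\circ u_{i}(a+r(\cdot))\sim v_{i,a}(a+r(\cdot))=v_{i,a}(a+\cdot).
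\]
For fixed $\zeta$, the second supposition holds with probability tending to $1$. By (\ref{eq2.3}), the first fails with probability at most $C(L)h\rho^{-n}+o(1)$. Integrating in $\zeta$ and putting $\xi=\zeta+a$, we get
\[
\limsup_{i\to\infty}\int\varphi(a)\left|\{\xi\in\Omega_{L}:[u_{i}]_{L,\xi}\neq[v_{i,a}]_{L,\xi}\}\right|da\leq C(L)h\rho^{-n}.
\]
The $j$-th term in the definition of $D$ is at most $2^{-j}|\Omega|$. So if $h$ is small and then $i$ is large, the probability that $D(u_{i},v_{i,a})>\eta$ is less than $\eta/(2T)$. In view of (\ref{eq3.4}), some $a$ gives (\ref{eq3.1}). This proves (a).

\medskip\noindent\textbf{Step 6: }We prove (b). Assume $D(u_{i},v)\to0$. Passing to a subsequence, we may assume that the energy measures converge to a finite measure $\mu$, and that $e_{i}^{\sigma}(x)\to\|v|_{x+\partial\sigma}\|$ a.e. for each $k$-simplex $\sigma$ with rational vertices. Let $P$ be a rational $k$-plane. For a.e. $y$, the plane $y+P$ meets $\Sigma_{v}$ in finitely many smooth points, transversally. Using (\ref{eq2.4}) with smaller and smaller $\sigma\subset P$, we find $\mu_{y}\{z\}\geq\kappa_{v}(z)$ at each such point $z\in\Omega$. By the area formula,
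\[
\mu\geq J\kappa_{v}\,\Hh^{m}\llcorner(\Sigma_{v}\cap\Omega),
\]
where $J$ is the Jacobian of the projection of $\Sigma_{v}$ to $P^{\perp}$. Taking the supremum of the densities over $P$ gives $|\mu|\geq\M(v)$. The existence of $u_{\eps}$ now follows from Lemma \ref{lem2.5} by a diagonal argument.

Finally, under the assumption in (c), each set $[L,N]$ with $\dim L\leq k-1$ is finite. Apply (\ref{eq2.3}) to $W=L+[0,b]$, triangulated so that $L$ and $b+L$ are subcomplexes. It shows that, in a compact subset of $\Omega_{L}$, the set where $[u_{i}]_{L,\xi+b}\neq[u_{i}]_{L,\xi}$ has measure at most $C|b|+o(1)$. As in Lemma \ref{lem2.4}, the indicator functions of the finitely many level sets of $\xi\mapsto[u_{i}]_{L,\xi}$ are then precompact in $L^{1}(\Omega_{L})$. A diagonal subsequence for $L_{1},L_{2},\dots$ is Cauchy for $D$.
\end{proof}

The use of grids in general position for lower bounds on (\ref{eq1.2}) appears in \cite{ABO,CO}, where the obstruction on the grid is recorded as a chain. In Step 3 the map on the skeleton is kept instead.

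\begin{proof}[Proof of Corollary \ref{cor1.1}]
The formula for the limit follows from parts (a) and (b) of Theorem \ref{thm1.1}. If $\mu$ is a weak limit as in the statement, then (a) gives
\[
|\mu|=\inf_{\mathcal{R}_{g}}\M\leq\int_{R}\fl{\theta}\,d\Hh^{m}\leq\int_{R}\theta\,d\Hh^{m}\leq|\mu|.
\]
Hence $\mu=\theta\Hh^{m}\llcorner R$ and $\theta\in\mathcal{V}$ a.e. Let $\phi_{s}$ be the flow of a smooth vector field with compact support in $\Omega$, and let $J_{s}$ be its Jacobian along $R$. Applying (a) to a subsequence of $u_{i}\circ\phi_{s}^{-1}$, we get
\[
\int_{R}\theta\,d\Hh^{m}=\inf_{\mathcal{R}_{g}}\M\leq\int_{R}\fl{(1+C|s|)\theta}\,J_{s}\,d\Hh^{m}.
\]
The function $|s|^{-1}(\fl{(1+C|s|)\theta}-\theta)$ lies between $0$ and $C\theta$, and at a.e. point it vanishes for small $s$. So the right side equals $\int_{R}\theta J_{s}\,d\Hh^{m}+o(s)$. Since $s$ can have either sign, the first variation is zero.
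\end{proof}

\end{document}
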